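\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\sEnd}{{\mathcal E}nd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The multiplicity of a rigid local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
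The quadrics which define the Betti moduli space of a compact K\"ahler manifold at an irreducible local system have a basis whose squares add up to zero. We deduce that the moduli space is smooth wherever it is a local complete intersection. We also determine the multiplicities of the rigid local systems on smooth projective varieties: they are all the positive integers except $2$ and $4$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\LL$ be an irreducible complex local system of rank $r$ on a connected compact K\"ahler manifold $X$, and let $M=M_B(X,r,\det\LL)$ be the moduli scheme of irreducible local systems with the same rank and determinant. One calls $\LL$ rigid if it is an isolated point of $M$. Its {\it multiplicity} is then the length of $\mathcal O_{M,\LL}$, and $\LL$ is cohomologically rigid when this length is $1$. On curves there is no other possibility, also in the presence of punctures \cite[Cor.~1.2.5]{Kat96}. In higher dimension, multiplicity $1$ is the hypothesis of the integrality theorem \cite[Theorem~1.1]{EG18}, and de Jong, Esnault and Groechenig \cite{dJEG22} showed that it can fail. This raises the question of which fat points, and more generally which singularities, $M$ can have.

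For general finitely presented groups, representation schemes have arbitrary singularities \cite{KM98}. In the K\"ahler case, $M$ is locally defined by quadrics in a vector space of even dimension, by Goldman--Millson \cite{GM88} and Simpson \cite{Sim92}. These conditions leave room, for instance, for the complete intersection $\C[u,v]/(u^2,v^2)$. We find a further condition which excludes it, and which is exact as far as multiplicities are concerned. We prove that
\begin{itemize}
\item[i)] the space of quadrics defining $M$ at $\LL$ has a basis $q_1,\ldots,q_N$, real for a quaternionic structure on the tangent space, with $q_1^2+\cdots+q_N^2=0$ (Theorem~\ref{thm:squares});
\item[ii)] if $M$ is a local complete intersection at $\LL$, then it is smooth there, and if it needs just one more equation, then it has the singularity of the rank $2$ projective example of \cite{dJEG22}, up to a smooth factor (Theorem~\ref{thm:ci});
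\item[iii)] a positive integer is the multiplicity of a rigid local system on a smooth projective variety if and only if it is different from $2$ and $4$ (Theorems~\ref{thm:mult} and~\ref{thm:exist}).
\end{itemize}
In particular, a rigid local system is cohomologically rigid if and only if its local ring is a complete intersection. The multiplicities $2$ and $4$ are excluded for the components of $M$ of any dimension. The results hold as well on quasi-projective varieties with fixed finite monodromies at infinity, and fail if those are not fixed, see Section~\ref{sec:qproj}. We do not obtain the full list of the local rings which occur, and we prove no new case of Simpson's conjectures.

The proof of i) combines the Jacobi identity with Simpson's K\"ahler identities and the Hodge--Riemann relations. That the obstruction map in a four-dimensional moduli problem is isotropic is familiar from $(-2)$-shifted symplectic geometry \cite{BBJ19}. What matters here is that the quadratic form stays non-degenerate on the span of the obstructions. The quaternionic structure is the one behind Fujiki's hyperk\"ahler structure \cite{Fuj91}. For {\it reduced} spaces, Verbitsky \cite{Ver99} showed that a hyperk\"ahler structure forces the normalization to be smooth. This gives no information on a fat point. The examples for iii) use semi-direct products as in Lubotzky--Magid \cite[(2.10.4)]{LM85}, turned into projective groups by Serre's construction as in \cite{dJEG22}. The even multiplicities require a new example, which comes from the Lie and Jordan products on $\mathfrak{sl}_4$.

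\section{A sum of squares}\label{sec:squares}

We keep the notation of the introduction. Let $d$ be the dimension of $X$ and $\omega$ a K\"ahler form. We set
\[ T=H^1(X,\sEnd^0(\LL)), \]
where $\sEnd^0$ stands for the trace-free endomorphisms. The graded commutator of forms induces a symmetric bilinear map $[\ ,\ ]:T\times T\to H^2(X,\sEnd^0(\LL))$. We use the following theorem.

\begin{thm}[{\cite{GM88}, \cite[Section~2]{Sim92}}]\label{thm:GM}
The analytic germ of the scheme $M$ at $\LL$ is isomorphic to the germ at $0$ of the subscheme of $T$ defined by $[a,a]=0$.
\end{thm}

The references treat all endomorphisms. The trace-free forms are a direct factor of the differential graded Lie algebra used there, and this factor controls the deformations with fixed determinant.

\begin{defn}\label{defn:bal}
A {\it balanced system} consists of a finite dimensional complex vector space $T$, an antilinear map $J:T\to T$ with $J^2=-1$, and linearly independent quadratic forms $q_1,\ldots,q_N$ on $T$, $N\ge0$, such that
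\begin{itemize}
\item[$(\star)$] $q_i(Ja)=\overline{q_i(a)}$ for all $i$ and all $a\in T$;
\item[$(\star\star)$] $q_1^2+\cdots+q_N^2=0$.
\end{itemize}
Its {\it algebra} is the graded ring $\Sym(T^\vee)/(q_1,\ldots,q_N)$.
\end{defn}

\begin{thm}\label{thm:squares}
There are a balanced system $(T,J,q_1,\ldots,q_N)$ on $T=H^1(X,\sEnd^0(\LL))$ and linearly independent classes $\eta_i\in H^2(X,\sEnd^0(\LL))$ such that
\[ [a,a]=q_1(a)\eta_1+\cdots+q_N(a)\eta_N . \]
In particular, $\widehat{\mathcal O}_{M,\LL}$ is the completion of the algebra of a balanced system.
\end{thm}

\begin{proof}
By Schur's lemma and Poincar\'e duality,
\begin{equation}\label{eq:top}
H^{2d}(X,\sEnd^0(\LL))=0.
\end{equation}
We recall the facts needed from \cite[Sections~1,~2]{Sim92}. The flat bundle $\LL$ has a harmonic metric \cite{Cor88}. Its connection is $D=D'+D''$ with
\[ D'=\partial+\theta^*,\qquad D''=\bar\partial+\theta, \]
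where $\partial+\bar\partial$ is unitary, $\theta$ is a $(1,0)$-form with values in the endomorphisms, and $\theta^*$ is its adjoint. We use the same letters for the induced operators on forms with values in $\sEnd^0(\LL)$, on which $\theta$ and $\theta^*$ act by graded commutators. The Laplacians satisfy $\Delta_D=2\Delta_{D'}=2\Delta_{D''}$ and commute with $\omega\wedge$. We identify cohomology classes with harmonic forms.

For a scalar form $\varphi$ and a trace-free endomorphism $u$, we put
\[ \tau(\varphi\otimes u)=-\bar\varphi\otimes u^*. \]
Let $C$ be multiplication by $i^{p-q}$ on $(p,q)$-forms, and let $J=C\tau$.

\begin{claim}\label{claim:J}
The antilinear operator $J$ preserves harmonic forms, one has $J^2=(-1)^k$ in degree $k$, and $J[a,b]=[Ja,Jb]$ in cohomology for $a,b\in T$.
\end{claim}

\begin{proof}
Both $\tau$ and $C$ are isometries and preserve the graded commutator of forms. They commute with each other and $\tau^2=1$, so $J^2=C^2=(-1)^k$. As $\partial+\bar\partial$ is unitary and $\tau(\theta)=-\theta^*$, we have
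\[ \tau D''=(\partial-\theta^*)\tau,\qquad\text{hence}\qquad JD''=iD'J. \]
Since $J$ is an antilinear isometry, this gives $J\Delta_{D''}=\Delta_{D'}J$. So $J$ commutes with the harmonic projection. The class $[a,b]$ is the harmonic projection of the commutator of the harmonic forms $a$ and $b$, and the claim follows.
\end{proof}

If $d\le1$, then $H^2(X,\sEnd^0(\LL))=0$ by \eqref{eq:top} and we take $N=0$. Assume $d\ge2$. On $H^2(X,\sEnd^0(\LL))$ we consider the symmetric bilinear form
\[ \langle\eta,\eta'\rangle=\int_X\tr(\eta\wedge\eta')\wedge\omega^{d-2}. \]

\begin{claim}\label{claim:pos}
One has $\langle\eta,J\eta\rangle>0$ for all $\eta\neq0$.
\end{claim}

\begin{proof}
Take $\eta$ harmonic. Then $\omega^{d-1}\wedge\eta$ is harmonic, so it is zero by \eqref{eq:top}. Thus $\eta$ is primitive at each point. Locally we write $\eta=\sum\varphi_k\otimes u_k$ with $\tr(u_ku_l^*)=\delta_{kl}$. Weil's formula for the primitive $2$-forms $\varphi_k$ yields
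\[ \tr(\eta\wedge J\eta)\wedge\omega^{d-2}=-\sum_k\varphi_k\wedge C\bar\varphi_k\wedge\omega^{d-2}=(d-2)!\sum_k|\varphi_k|^2\,{\rm vol}. \qedhere \]
\end{proof}

Let $O\subset H^2(X,\sEnd^0(\LL))$ be the span of the classes $[a,a]$, $a\in T$. By Claim~\ref{claim:J}, $J$ restricts to a real structure on $O$. By Claim~\ref{claim:pos}, the form $\langle\ ,\ \rangle$ is real and positive definite on the real points of $O$. Let $\eta_1,\ldots,\eta_N$ be a real orthonormal basis, and define $q_i$ by $[a,a]=\sum q_i(a)\eta_i$. The $q_i$ are linearly independent because the $[a,a]$ span $O$, and $(\star)$ follows from Claim~\ref{claim:J}.

Finally, let $\alpha$ be a closed $1$-form representing $a$, so that $2\alpha\wedge\alpha$ represents $[a,a]$. Moving a $1$-form past a $3$-form under the trace gives $\tr(\alpha^4)=-\tr(\alpha^4)$. Therefore
\[ \sum_i q_i(a)^2=\langle[a,a],[a,a]\rangle=4\int_X\tr(\alpha^4)\wedge\omega^{d-2}=0, \]
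which is $(\star\star)$. The last assertion follows from Theorem~\ref{thm:GM}.
\end{proof}

\section{Complete intersections and small multiplicities}\label{sec:cons}

The $q_i$ of Theorem~\ref{thm:squares} are linearly independent and of the same degree, so they generate their ideal minimally. Let $c=\dim T-\dim_\LL M$ be the height of this ideal. Then $N\ge c$, with equality if and only if $M$ is a local complete intersection at $\LL$.

\begin{thm}\label{thm:ci}
If $N=c$, then $M$ is smooth at $\LL$. If $N=c+1$, then
\[ \widehat{\mathcal O}_{M,\LL}\cong\C[[u,v,t_1,\ldots,t_e]]/(u^2,uv,v^2),\qquad e=\dim_\LL M. \]
\end{thm}

\begin{proof}
If $N=0$, then $c=0$ and $M$ is smooth at $\LL$. Assume $N>0$, so $c>0$. For $N=1$ or $2$, the identity $(\star\star)$ would make the $q_i$ linearly dependent. Hence $N\ge3$, and the quadric $Q\subset\P^{N-1}$ defined by $\sum z_i^2=0$ is smooth and irreducible, of dimension $N-2$.

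A general subspace of $T$ of dimension $c$ meets the cone $\{q_1=\cdots=q_N=0\}$ only in $0$. By $(\star\star)$, the $q_i$ define on its projectivization a morphism
\[ \phi:\P^{c-1}\to Q,\qquad \phi^*\mathcal O(1)=\mathcal O(2). \]
It is finite as $\mathcal O(2)$ is ample. So $c-1\le N-2$, which proves the first assertion.

If $N=c+1$, then $\phi$ is surjective. By Lazarsfeld's theorem \cite[Theorem~4.1]{Laz84}, a smooth complex projective variety of dimension $n\ge 1$ onto which $\P^n$ surjects is isomorphic to $\P^n$. A smooth quadric of dimension at least $2$ is not a projective space. So $N=3$. The linearly independent quadrics
\[ f=q_1+iq_2,\qquad g=-q_1+iq_2,\qquad h=q_3 \]
satisfy $fg=h^2$. By unique factorization, $(f,g,h)=(wu^2,wv^2,wuv)$ for homogeneous polynomials $u,v,w$ with $\deg u=\deg v$. Linear independence forces $u,v$ to be independent linear forms and $w$ to be constant. This proves the second assertion.
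\end{proof}

We turn to multiplicities. For a balanced system, we denote by
\[ q:\Sym^2T\to\C^N \]
the surjective linear map with $q(a^2)=(q_1(a),\ldots,q_N(a))$. Its kernel is dual to the degree $2$ part of the algebra. A subspace of $T$ which is stable under $J$ has even dimension.

\begin{lem}\label{lem:plane}
Let $P\subset T$ be a $J$-stable subspace of dimension $2$. Then $q$ is either zero or injective on $\Sym^2P$.
\end{lem}

\begin{proof}
Choose a basis $a,Ja$ of $P$ and put $x=q(a^2)$, $y=q(a\cdot Ja)$. By $(\star)$ we have $q((Ja)^2)=\bar x$ and $\bar y=q(Ja\cdot J^2a)=-y$. By $(\star\star)$, the vector $x+2ty+t^2\bar x$ is isotropic for the standard bilinear form on $\C^N$, for all $t\in\C$. Expanding in $t$ gives
\[ x\cdot x=x\cdot y=y\cdot\bar x=\bar x\cdot\bar x=0,\qquad |x|^2=x\cdot\bar x=-2\,y\cdot y=2|y|^2 . \]
If $x=0$, then $y=0$ as well. Otherwise the Gram matrix of $x,y,\bar x$ is antidiagonal and invertible, so these vectors are linearly independent.
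\end{proof}

\begin{prop}\label{prop:length}
Let $A$ be the algebra of a balanced system, and assume that its length $m$ is finite. Then $m\neq2,4$. If $m\le6$, then $A$ is determined by $m$ up to isomorphism.
\end{prop}

\begin{proof}
If $T=0$, then $A=\C$. If $\dim T=2$, then $q\neq0$ since $m$ is finite, so $q$ is injective by Lemma~\ref{lem:plane}. Thus $A=\C[u,v]/(u,v)^2$ and $m=3$. Otherwise $\dim T\ge4$ and $m\ge5$, with equality only if $\dim T=4$ and the maximal ideal has square zero.

If $m=6$, then $\dim T=4$ and the kernel of $q$ is a line $\C F\subset\Sym^2T$. By $(\star)$ this line is stable under $J$, hence so is the image of $F:T^\vee\to T$. If this image had dimension $2$, Lemma~\ref{lem:plane} would give $\dim\ker(q)\ge3$. So $F$ is non-degenerate. It is then unique up to $GL(T)$, and it determines $A$.
\end{proof}

The multiplicity of an irreducible component of $M$ is the length of the local ring of $M$ at its generic point.

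\begin{thm}\label{thm:mult}
No irreducible component of $M$ has multiplicity $2$ or $4$. The local ring of a rigid local system of multiplicity $m\le6$ depends only on $m$.
\end{thm}

\begin{proof}
For isolated points this is Theorem~\ref{thm:squares} together with Proposition~\ref{prop:length}. Let $Z$ be any component. We replace $\LL$ by a general point of $Z$. Then near $\LL$, the scheme $M_{\rm red}$ is smooth and equal to $Z$, and the Zariski tangent spaces of $M$ have constant dimension.

By Theorem~\ref{thm:GM}, the same holds near $0$ for the cone defined by the $q_i$. A reduced cone which is smooth at its vertex is a linear subspace, say $T_0\subset T$. The tangent space of the cone at $a\in T_0$ is $\{b\in T,\ q(a\cdot b)=0\}$, and at $a=0$ it is $T$. Hence
\[ T_0=\{a\in T,\ q(a\cdot b)=0\ \text{for all}\ b\in T\}. \]
By $(\star)$ this subspace is stable under $J$. So $J$ and the $q_i$ define a balanced system on $T/T_0$. Its algebra $A$ has finite length, and $\widehat{\mathcal O}_{M,\LL}$ is a power series ring over $A$. The multiplicity of $Z$ is the Hilbert--Samuel multiplicity of this ring, that is, the length of $A$. We conclude by Proposition~\ref{prop:length}.
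\end{proof}

\section{Finite monodromy and commuting matrices}\label{sec:finite}

We call {\it datum} a triple $(G,V,W)$, where $G$ is a finite group, $\rho:G\to GL(V)$ is an irreducible complex representation, and $W$ is a finite dimensional representation of $G$ over $\Q$ with $W^G=0$. We denote by $B(G,V,W)$ the graded coordinate ring of the scheme
\[ \{\varphi\in\Hom_G(W,\End^0V),\ \ [\varphi(w),\varphi(w')]=0\ \text{for all}\ w,w'\in W\}. \]
We choose a $G$-stable lattice $\Lambda\subset W$ and view $\rho$ as a representation of $\Gamma=\Lambda\rtimes G$.

\begin{prop}\label{prop:comm}
The completed local ring at $\rho$ of the moduli scheme of irreducible representations of $\Gamma$ with determinant $\det\rho$ is the completion of $B(G,V,W)$ at the origin.
\end{prop}

\begin{proof}
As $\rho$ is irreducible, the completed local ring pro-represents the functor of deformations of $\rho$ with fixed determinant. Let $\rho_R$ be such a deformation over a local Artin $\C$-algebra $R$. Since $H^1(G,\End V)=0$, we may conjugate $\rho_R$ so that it is equal to $\rho$ on $G$. The result is unique, as the centralizer of $\rho(G)$ consists of scalars.

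The restriction of $\rho_R$ to $\Lambda$ is trivial modulo the maximal ideal and has determinant $1$. Its logarithm is an additive $G$-equivariant map $\varphi:\Lambda\to\End^0V\otimes R$ whose values commute and vanish modulo the maximal ideal. Conversely, such a map $\varphi$ defines the deformation $(\lambda,g)\mapsto\exp(\varphi(\lambda))\rho(g)$. The two constructions are mutually inverse and functorial in $R$.
\end{proof}

We say that the datum is {\it even} if $W\cong W_0\oplus W_0$ for a rational representation $W_0$.

\begin{prop}\label{prop:serre}
If the datum is even and $B(G,V,W)$ has finite length, then $B(G,V,W)$ is the local ring of a rigid local system of rank $\dim V$, with finite monodromy, on a smooth projective surface.
\end{prop}

\begin{proof}
We argue as in \cite[Section~3]{dJEG22}. By \cite[Prop.~15]{Ser58}, the group $G$ acts freely on some simply connected smooth projective variety $P$ of dimension at least $2$. Let $E$ be an elliptic curve and $\Lambda_0\subset W_0$ a $G$-stable lattice. The smooth projective variety
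\[ \big((E\otimes_\Z\Lambda_0)\times P\big)/G \]
has fundamental group $(\Lambda_0\oplus\Lambda_0)\rtimes G$. By the Lefschetz theorem, so does a general complete intersection surface in it. We apply Proposition~\ref{prop:comm}.
\end{proof}

The next lemma adds variables of square zero. Let $S$ be the standard representation of the symmetric group $S_3$ over $\Q$. In a real orthonormal basis of $S$ we have
\[ \End(S_\C)=\C\cdot1\oplus\C\cdot z\oplus\iota(S_\C),\qquad z=\begin{pmatrix}0&-1\\1&0\end{pmatrix}. \]
Here $z$ spans the sign character, and $\iota$ is an equivariant isomorphism onto the trace-free symmetric matrices. These matrices anticommute with $z$, and they do not all commute with each other.

\begin{lem}\label{lem:add}
Let $(G,V,W)$ be a datum, $B=B(G,V,W)$, and $h\ge0$. The ring of the datum
\[ G'=G\times S_3,\qquad V'=V\otimes S_\C,\qquad W'=(W\otimes\sgn)\oplus S^{\oplus h} \]
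is $B[t_1,\ldots,t_h]/(t_jt_k,\ t_jB_{>0})$. In particular, its length is ${\rm length}(B)+h$.
\end{lem}

\begin{proof}
By Schur's lemma and $W^G=0$, the $G'$-equivariant maps $\varphi':W'\to\End^0V'$ are exactly those given by
\[ \varphi'(w)=\varphi(w)\otimes z,\qquad\varphi'(s^{(j)})=t_j\cdot1\otimes\iota(s), \]
with $\varphi\in\Hom_G(W,\End^0V)$ and $t_j\in\C$. Here $s^{(j)}$ denotes $s$ in the $j$-th copy of $S$. The commutators are
\[ -[\varphi(w),\varphi(w')]\otimes1,\qquad 2t_j\,\varphi(w)\otimes z\iota(s),\qquad t_jt_k\cdot1\otimes[\iota(s),\iota(s')]. \]
Their entries span, respectively, the defining quadrics of $B$, the products of the $t_j$ with the coordinates of $\varphi$, and the monomials $t_jt_k$.
\end{proof}

Applied to the trivial datum $(1,\C,0)$ with $h$ even, the lemma produces all odd lengths. The case $h=2$ is the rank $2$ example of \cite[Section~3]{dJEG22}, the local ring of which is therefore $\C[u,v]/(u,v)^2$.

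\section{A rigid local system of multiplicity six}\label{sec:six}

Let $\sigma_v$, $v\in\F_2^4$, be the sixteen Hermitian matrices which are tensor products of two of
\[ \begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&-i\\i&0\end{pmatrix}. \]
They are indexed in such a way that $\sigma_0=1$ and
\[ \sigma_v^2=1,\qquad\sigma_u\sigma_v\in\C^\times\sigma_{u+v},\qquad\sigma_u\sigma_v=(-1)^{(u,v)}\sigma_v\sigma_u \]
for a symplectic form $(\ ,\ )$ on $\F_2^4$. The $\sigma_v$ with $v\neq0$ form a basis of $\fs=\mathfrak{sl}_4(\C)$. We denote their $\Q$-span by $\fs_\Q$.

Let $G\subset GL(\fs)$ be the group generated by the conjugations by $g_v=(1+i\sigma_v)/\sqrt2$, $v\ne0$. It is known as the Clifford group. We have
\[ g_v\sigma_ug_v^{-1}=\begin{cases}\sigma_u&\text{if }(u,v)=0,\\ i\sigma_v\sigma_u=\pm\sigma_{u+v}&\text{if }(u,v)=1.\end{cases} \]
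So $G$ acts by signed permutations, is finite, and preserves $\fs_\Q$. On the indices it acts through the group generated by the transvections, which is $Sp_4(\F_2)$. It contains the group $K$ of the conjugations by the $\sigma_v$, because $g_v^2=i\sigma_v$.

The Lie product and the trace-free Jordan product define $F,D:\fs\to\End\fs$ by
\[ F(s)t=st-ts,\qquad D(s)t=st+ts-\tfrac12\tr(st)\cdot1. \]
These two maps are $PGL_4(\C)$-equivariant and linearly independent. The following lemma is a form of the known fact that the Clifford group is a unitary $3$-design \cite{Zhu17}. We include the proof.

\begin{lem}\label{lem:design}
The representation $\fs$ of $G$ is irreducible, and $F,D$ is a basis of $\Hom_G(\fs,\End^0\fs)$.
\end{lem}

\begin{proof}
The group $K$ acts on the lines $\C\sigma_u$, $u\neq0$, through its fifteen non-trivial characters, and $G$ permutes these lines transitively. So $\fs$ is irreducible. As it is non-trivial, every equivariant map $\fs\to\End\fs$ has trace-free values.

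Such a map is the same as an equivariant map $\fs\otimes\fs\to\fs$. By $K$-equivariance, the latter kills $\sigma_u\otimes\sigma_u$, and for $u\neq v$ it sends $\sigma_u\otimes\sigma_v$ to a multiple of $\sigma_{u+v}$. By Witt's theorem, the ordered pairs of distinct non-zero vectors form two orbits under $Sp_4(\F_2)$, according to the value of $(u,v)$. So the space of equivariant maps has dimension at most $2$.
\end{proof}

\begin{prop}\label{prop:six}
One has
\[ B(G,\fs,\fs_\Q\oplus\fs_\Q)=\C[x_1,x_2,y_1,y_2]/(x_jx_k,\ x_jy_k+x_ky_j,\ y_jy_k)_{1\le j,k\le2}. \]
This ring has length $6$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:design}, the equivariant maps $\varphi$ are given on the $j$-th copy of $\fs_\Q$ by $\varphi(s^{(j)})=x_jF(s)+y_jD(s)$. Differentiating the $PGL_4(\C)$-equivariance of $F$ and $D$ gives
\[ [F(s),F(t)]=F([s,t]),\qquad[F(s),D(t)]=D([s,t])=[D(s),F(t)]. \]
Hence
\[ [\varphi(s^{(j)}),\varphi(t^{(k)})]=x_jx_k\,F([s,t])+(x_jy_k+x_ky_j)\,D([s,t])+y_jy_k\,[D(s),D(t)]. \]
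It remains to see that the three bilinear maps of $(s,t)$ on the right are linearly independent. The first two are, because $[\fs,\fs]=\fs$. They both vanish on $s=\sigma_u$, $t=\sigma_v$ when $u,v$ are distinct, non-zero and orthogonal. For this pair we have $D(s)s=0$ and $D(t)s=2st$, so
\[ [D(s),D(t)]s=D(s)(2st)=4t\neq0 . \]
This proves the formula for the ring. It has the basis $1,x_1,x_2,y_1,y_2,x_1y_2$.
\end{proof}

\begin{thm}\label{thm:exist}
For every positive integer $m\neq2,4$, there is a rigid local system of multiplicity $m$ on a smooth projective surface. It can be taken of rank $2$ if $m$ is odd, and of rank $30$ if $m$ is even.
\end{thm}

\begin{proof}
If $m$ is odd, we apply Lemma~\ref{lem:add} to the trivial datum with $h=m-1$. If $m\ge6$ is even, we apply it to the datum of Proposition~\ref{prop:six} with $h=m-6$. In both cases $h$ is even, so we obtain an even datum whose ring has length $m$. We conclude by Proposition~\ref{prop:serre}.
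\end{proof}

\begin{rmk}
Petrov's product argument, given at the end of \cite{dJEG22}, yields the same multiplicities with infinite monodromy. Let $\LL'$ be an irreducible cohomologically rigid local system with infinite monodromy on a smooth projective variety $X'$. By the K\"unneth formula, the natural map
\[ H^k(X,\sEnd^0(\LL))\to H^k(X\times X',\sEnd^0(\LL\boxtimes\LL')) \]
is bijective for $k=1$ and injective for $k=2$. It respects the bracket, so $\LL$ and $\LL\boxtimes\LL'$ have the same local ring by Theorem~\ref{thm:GM}.
\end{rmk}

\section{The quasi-projective case}\label{sec:qproj}

Let $U$ be the complement of a strict normal crossings divisor $\Delta$ in a connected smooth projective variety $\bar U$. Let $\LL$ be an irreducible local system of rank $r$ on $U$ with finite monodromies around the components of $\Delta$. We denote by $M_B(U,r,\det\LL,{\rm mon}(\LL))$ the moduli scheme in which their conjugacy classes are fixed, see \cite[Section~2]{EG18}.

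\begin{prop}\label{prop:qproj}
The scheme $M_B(U,r,\det\LL,{\rm mon}(\LL))$ is open and closed in the Betti moduli scheme, with fixed determinant, of a smooth projective variety. Hence its completed local rings come from balanced systems, and Theorems~\ref{thm:ci} and~\ref{thm:mult} hold for it.
\end{prop}

\begin{proof}
By Kawamata's covering lemma in its Galois form \cite[Theorem~1-1-1]{KMM87}, there is a finite Galois cover $Y\to\bar U$, with $Y$ smooth projective, whose ramification indices along $\Delta$ are divisible by the orders of the monodromies of $\LL$. Let $H$ be its group, and let $\Delta'$ be the union of $\Delta$ and the branch divisor. Let $P$ be a simply connected smooth projective variety on which $H$ acts freely, and put $X=(Y\times P)/H$.

Then $\pi_1(X)$ is the quotient of $\pi_1(\bar U\setminus\Delta')$ by the relations $\gamma^{n_\gamma}=1$, where $\gamma$ runs through small loops around the components of $\Delta'$ and $n_\gamma$ is the ramification index. So $\LL$ defines a local system on $X$. The subscheme $\{g^n=1\}$ of $GL_r$ is a finite disjoint union of reduced conjugacy classes. Thus it is an open and closed condition on $M_B(X,r,\det\LL)$ that each $\gamma$ have the same conjugacy class as in $\LL$. This class is trivial for the components of $\Delta'$ which are not in $\Delta$, so the condition defines $M_B(U,r,\det\LL,{\rm mon}(\LL))$.
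\end{proof}

\begin{rmk}
If the monodromies at infinity are not fixed, every multiplicity occurs. Let $\Lambda\subset S^{\oplus h}$ be an $S_3$-stable lattice, and $U=((\G_m\otimes_\Z\Lambda)\times P)/S_3$, with $P$ as in Proposition~\ref{prop:serre}. Then $\pi_1(U)=\Lambda\rtimes S_3$. By Proposition~\ref{prop:comm} and Lemma~\ref{lem:add}, the standard representation of $S_3$ is an isolated point of $M_B(U,2,\sgn)$ with local ring $\C[t_1,\ldots,t_h]/(t_1,\ldots,t_h)^2$, of length $h+1$. For $h=1$ this is the example of \cite[(2.10.4)]{LM85} and \cite[Section~4]{dJEG22}. Its local ring $\C[t]/(t^2)$ is a non-reduced complete intersection.
\end{rmk}

\end{document}
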